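\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\pmax}{p_{\max}}

\title{Optimal Approximation Ratios for Flow-time\\ in the Concurrent Open-Shop Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the concurrent open shop, each of $n$ jobs has an operation on each of $m$ machines, and a job is finished when its last operation is. Kulkarni and Li gave an $O(\log(m\log P))$ approximation for the sum of general delay costs, where $P$ is the spread of the processing lengths. The known lower bound is $\Omega(\log m)$.

We close this gap for weighted flow-time with a polynomial time $O(\log m)$ approximation. For general delay costs we obtain the optimal ratio $O(\log m)$ in quasi-polynomial time when processing lengths are quasi-polynomially bounded. In polynomial time we obtain the ratio $O(\log(m\log n))$ for arbitrary processing lengths, which is new even on one machine. The main tool is a sequence of slightly infeasible solutions, each computed accurately relative to its predecessors, of which a random six are almost feasible together.
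\end{abstract}

\section{Introduction}

A job in a large computing system is usually spread over many machines, and its owner waits for the slowest piece. The concurrent open shop is the simplest model of this situation, and it is a special case of coflow scheduling. The natural measure of the wait is the \emph{flow-time} $C_j-r_j$, the time from the release of job $j$ to its completion.

We work with the \emph{general delay costs} of Bansal and Pruhs \cite{BP14}. Each job has a non-decreasing cost function $g_j$ with non-negative integer values, and we minimize $\sum_j g_j(C_j)$. Three examples are:
\begin{itemize}
\item weighted flow-time, where $g_j(t)=w_j(t-r_j)$;
\item the $q$th power of the weighted $\ell_q$-norm of flow-times, where $g_j(t)=w_j(t-r_j)^q$;
\item weighted tardiness, where $g_j$ is zero up to a due date and linear afterwards.
\end{itemize}

\subsection{Concurrent Open-shop Scheduling Problem}

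There are $m$ machines and $n$ jobs. Job $j$ is released at an integer time $r_j$ and needs an integer amount $p_{ij}\ge0$ of processing on machine $i$. Preemption is allowed, and operations of one job may run simultaneously. Let $\pmax=\max_{i,j}p_{ij}$, and let $P$ be the ratio of $\pmax$ to the smallest non-zero length.

Garg, Kumar and Pandit \cite{GKP07} showed that even unweighted flow-time is hard to approximate within $\Omega(\log m)$. Kulkarni and Li \cite{KL18} gave an $O(\log(m\log P))$ approximation for general delay costs. This extends the $O(\log\log P)$ bound of \cite{BP14} for one machine, which has remained the best polynomial time bound (see \cite{ARW25}).

Later progress has been on one machine. For weighted flow-time, Batra, Garg and Kumar \cite{BGK18} found a pseudo-polynomial constant approximation, and Feige, Kulkarni and Li \cite{FKL19} made it polynomial. Armbruster, Rohwedder and Wiese then obtained a PTAS \cite{ARW23} and a simple constant approximation for all $\ell_q$-norms \cite{ARW24}. For general costs they gave a $(2+\epsilon)$ approximation in time quasi-polynomial in $n$ and $\pmax$ \cite{ARW25}. Running these algorithms on each machine separately loses a factor of $m$. So the best ratio we know of for weighted flow-time is $O(\min\{m,\log(m\log P)\})$, and the same holds for general costs in quasi-polynomial time.

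Our algorithms are randomized. They always return a valid schedule, and the ratios hold in expectation. Logarithms in ratios are understood to be at least $1$. As in \cite{KL18}, running times also depend polynomially on the bit length of the costs.

\begin{theorem}\label{thm:poly}
For general delay costs in the concurrent open shop, there is a polynomial time $O(\log(m\log n))$ approximation algorithm.
\end{theorem}

Together with \cite{KL18}, this replaces $P$ by $\min\{n,P\}$. When the lengths are exponential in $n$, the single machine ratio falls from $O(\log n)$ to $O(\log\log n)$. The next two theorems remove the doubly logarithmic term.

\begin{theorem}\label{thm:flow}
For weighted flow-time in the concurrent open shop, there is a polynomial time $O(\log m)$ approximation algorithm. For the weighted $\ell_q$-norm with fixed $q\ge1$, there is an $O((\log m)^{1/q})$ approximation algorithm whose running time is polynomial in the input size and $\pmax$.
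\end{theorem}

\begin{theorem}\label{thm:quasi}
Let $N=nm\pmax$. For general delay costs in the concurrent open shop, there is an $O(\log m)$ approximation algorithm running in time $2^{\mathrm{polylog}\,N}$. There is also an $O(1)$ approximation algorithm running in time $2^{m^2\mathrm{polylog}\,N}$.
\end{theorem}

The ratio for weighted flow-time matches the lower bound of \cite{GKP07}. The ratio $O(\log m)$ in Theorem~\ref{thm:quasi} is optimal unless NP has randomized quasi-polynomial time algorithms, because set cover with $m$ elements and $k$ sets is a special case with $\pmax\le k$. Indeed, make each set a job with $0/1$ operations that pays $1$ if it finishes after time $k$, and add a job with hard deadline $k$ that raises the load of every machine to $k+1$.

One would like the ratio $O(\log m)$ for general costs in polynomial time. We do not achieve this; already for $m=1$ it is an open problem of \cite{BP14}. We prove the three theorems in Sections~\ref{sec:lp}, \ref{sec:flow} and \ref{sec:quasi}.

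\subsection{Overview of the Algorithms and Techniques}

\paragraph{Rounding the linear program.}
Following \cite{BP14,KL18}, we pass to a covering problem, solve its knapsack-cover relaxation \cite{CFLP00}, and divide the constraints into light and heavy ones (see also \cite{CGK10}). The dependence on $P$ comes from the heavy constraints. We exploit a property that general covering instances lack: the demands of two crossing time intervals force a demand on their union. As a result, the constraints that contain a fixed time reduce to two simple geometric families. Each job meets $O(\log n)$ such families per machine. Splitting ranges at the nodes of a tree to obtain a doubly logarithmic bound is an idea of Aronov, Ezra and Sharir \cite{AES10}.

\paragraph{Combining nearly feasible solutions.}
Theorem~\ref{thm:poly} is already optimal when $m\ge(\log n)^{\Omega(1)}$. For smaller $m$ we use dynamic programming. Exact states are too large, and rounding them produces infeasible solutions. We therefore run the dynamic program many times, and in each run keep the rounding error small compared to the distance from every earlier solution. For most pairs of runs, what one solution selects and the other does not is enough to cover the error. The union of three random pairs then fails so rarely that a crude repair is affordable.

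For flow-time we use the dyadic structure of \cite{BGK18} and, as in \cite{ARW24}, a state of one number per machine. For general costs we cut every interval into two pieces, as in \cite{ARW25}. The use of overlapping scale classes to remove the dependence on $\pmax$ comes from \cite{FKL19}; we merge the classes differently, using random grids.

\section{General Delay Costs in Polynomial Time}\label{sec:lp}

\subsection{Reduction to a covering problem}

We discard jobs with no work. The instance splits wherever consecutive release times differ by more than $n\pmax$, so we may assume $0\le r_j\le(n-1)n\pmax$. Let $H$ be the least power of two above $n^2\pmax$. \emph{Times} are the integers in $[0,H)$. Deadlines $D_j\ge r_j$ can be met, by running Earliest Deadline First on each machine, if and only if
\begin{equation}\label{eq:edf}
\sum_{j:\ r_j\ge s,\ D_j\le t}p_{ij}\le t-s\qquad\text{for all $i$ and all $s\le t$}
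\end{equation}
(see \cite{BP14}). The condition is automatic for $t\ge H$.

For each job $j$, partition the times $r_j,\dots,H-1$ into intervals. Each interval $I_a$ defines an \emph{item} $a$ with release time $r_a=r_j$, sizes $p_{ia}=p_{ij}$, last time $e_a=\max I_a$, and cost $g_j(e_a+1)$. Selecting $a$ allows $j$ to be unfinished during $I_a$. Let $A_t$ be the set of items whose interval contains $t$. For sets of items $G$ and $Y$, define the \emph{load}
\[
\ell_i(G,s;Y)=\sum_{a\in G\setminus Y:\ r_a\ge s}p_{ia}.
\]
A selection $Y$ is \emph{feasible} if
\begin{equation}\label{eq:cover}
\ell_i(A_t,s;Y)\le t-s\qquad\text{for all $i$ and all times $s\le t$.}
\end{equation}
It suffices to impose this when $s$ is a release time and $t$ is the first time of some item.

A feasible $Y$ contains an item of every job, by the case $s=t=r_j$. Let $D_j$ be one more than the last time covered by a selected item of $j$. These deadlines satisfy \eqref{eq:edf} and cost at most $\cost(Y)$. Conversely, any schedule gives a feasible selection: take the items of each job $j$ that meet $[r_j,C_j)$.

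For general costs we use the maximal intervals on which $g_j(t+1)$ is zero or stays in one range $[2^k,2^{k+1})$. Then the cheapest feasible selection $Y^*$ has $\cost(Y^*)\le4\,\OPT$.

Our rounding tool is the following extension of the quasi-uniform sampling of \cite{Var10,CGKS12}. A family of subsets (\emph{ranges}) of a ground set is \emph{$\phi$-sparse} if, on every set of $z$ elements, it has at most $z\phi k^{O(1)}$ distinct traces of size at most $k$.

\begin{theorem}[\cite{BP12}]\label{thm:multi}
Consider a $\phi$-sparse family in which every range has an integer requirement. Let $x$ assign values in $[0,1]$ to the elements so that every range receives at least its requirement. In randomized polynomial time one can find a set of cost $O(\log\phi)\cost(x)$ that contains the required number of elements of every range.
\end{theorem}

Two kinds of families are $O(1)$-sparse.
\begin{itemize}
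\item[(A)] Each element has an interval and a key, and a range consists of the elements whose interval contains a given point and whose key is at least a given value. As the point moves, the set of elements containing it changes $2z$ times, so there are $O(zk)$ traces.
\item[(B)] The elements are points in $\mathbb R^3$, and a range consists of those that dominate a given point. A union of translated octants has linear complexity, so there are $O(zk^2)$ traces by the Clarkson--Shor bound \cite{CS89}.
\end{itemize}

\subsection{Covering light constraints}

The next lemma is the first half of the algorithm of \cite{KL18}. We state it for arbitrary demands. A \emph{covering program} is a list of constraints $(i,s,t)$, each requiring that the selected items of $A_t$ with $r_a\ge s$ have total size on machine $i$ at least a given demand.

\begin{lemma}\label{lem:light}
Given a covering program with optimum $Y^*$, we can compute in polynomial time a vector $x$ with $\cost(x)\le\cost(Y^*)$ and a set $S$ of cost $O(\log m)\cost(Y^*)$ with the following properties. Every item outside $S$ has $x_a<1/20$. If $S$ leaves a residual demand $d>0$ in constraint $(i,s,t)$, then the items of $A_t\setminus S$ with $r_a\ge s$ and $p_{ia}>2d$ have $x$-mass at least $1/2$.
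\end{lemma}

\begin{proof}
Using the ellipsoid method as in \cite{CFLP00}, find $x$ with $\cost(x)\le\cost(Y^*)$ that satisfies the knapsack-cover inequalities for $S_0=\{a:x_a\ge1/20\}$. That is, if $S_0$ leaves a residual demand $d>0$ in a constraint, then the other items of that constraint satisfy $\sum_a\min\{p_{ia},d\}x_a\ge d$.

For each constraint and each $k\ge0$, let $R_k$ be the set of its items outside $S_0$ with $p_{ia}\in[2^k,2^{k+1})$. Give this range the requirement $\lfloor20x(R_k)\rfloor$. For fixed $i$ and $k$ the ranges are of kind (A), and each item has one class per machine. So the family is $O(m)$-sparse. Apply Theorem~\ref{thm:multi} to $20x$ to get a set $S_1$, and let $S=S_0\cup S_1$.

Suppose the items of size at most $2d$ contribute at least $d/2$ to the knapsack-cover inequality. Then $S_1$ supplies at least
\[
\sum_{2^k\le2d}2^k\bigl(20x(R_k)-1\bigr)\ge5d-4d=d.
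\]
Otherwise the items of size above $2d$ have mass at least $1/2$. Either $S_1$ contains one of them and the constraint is satisfied, or they all lie outside $S$.
\end{proof}

\begin{corollary}\label{cor:oracle}
A covering program in which all items have the same interval can be approximated within $O(\log m)$ in polynomial time.
\end{corollary}

\begin{proof}
It remains to hit the ranges $\{a\notin S:r_a\ge s,\ p_{ia}>2d\}$. For each machine they are of kind (B). Apply Theorem~\ref{thm:multi} to $2x$.
\end{proof}

\subsection{Covering heavy constraints}

Apply Lemma~\ref{lem:light} to \eqref{eq:cover}. Let $D_j$ be one more than the last time covered by an item of $j$ in $S$, or $r_j$ if there is none. Write $D_a=D_j$ for the items of $j$. Fix a machine and drop its index. Below, $s$, $s'$ and $y$ are release times, and $t$ and $t'$ are first times of items. Define
\[
d(s,t)=\sum_{j:\ r_j\ge s,\ D_j\le t}p_j-(t-s),\qquad
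G(s,t)=\{a: r_a\ge s,\ D_a\le t\le e_a\}.
\]
Selecting an item of $G(s,t)$ moves the deadline of its job past $t$. Suppose $d(s,t)>0$. Then $S$ leaves a residual demand of at least $d(s,t)$, and none of the large items of Lemma~\ref{lem:light} belongs to a job with $D_j>t$. Hence
\begin{equation}\label{eq:heavy}
d(s,t)>0\quad\Longrightarrow\quad x\bigl(\{a\in G(s,t):p_a>2d(s,t)\}\bigr)\ge1/2 .
\end{equation}

For $s\le s'\le t$ put
\[
\Delta(s,s',t)=d(s,t)-d(s',t)=\sum_{j:\ s\le r_j<s',\ D_j\le t}p_j-(s'-s).
\]
This is non-decreasing in $t$. It increases by $p_j$ when $t$ reaches the deadline of a job $j$ released in $[s,s')$.

\begin{definition}
A constraint $X=(s,t)$ is \emph{critical} if $d(s,t)>0$ and $\Delta(s,s',t)>0$ for all $s'\in(s,t]$. For critical $X$, let $\pi(X)$ be the largest number such that the items of $G(X)$ of size at least $\pi(X)$ have mass at least $1/4$. We say that $X$ \emph{uses} these items.
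\end{definition}

By \eqref{eq:heavy}, $\pi(X)>2d(X)$. It is enough to select one used item for every critical constraint. Indeed, if $d(s,t)>0$, take the last $s'\in[s,t]$ that maximizes $d(s',t)$. Then $(s',t)$ is critical, and any item it uses lies in $G(s,t)$ and has size above $d(s,t)$.

\begin{lemma}\label{lem:cross}
If $X=(s,t)$ and $X'=(s',t')$ are critical and $s<s'\le t\le t'$, then
\[
\Delta(s,s',t')<\tfrac12\max\{\pi(X),\pi(X')\}.
\]
\end{lemma}

\begin{proof}
We have $d(s,t')=\Delta(s,s',t')+d(X')$, and both terms are positive. Consider an item $a\in G(s,t')$ with $p_a>2d(s,t')$. If $r_a\ge s'$, then $a\in G(X')$. If $r_a<s'$, then $D_a\le t$, since otherwise
\[
\Delta(s,s',t')\ge\Delta(s,s',t)+p_a>d(s,t').
\]
In this case $a\in G(X)$. By \eqref{eq:heavy}, one of $G(X)$ and $G(X')$ has mass at least $1/4$ on sizes above $2d(s,t')$. Thus $\max\{\pi(X),\pi(X')\}>2d(s,t')>2\Delta(s,s',t')$.
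\end{proof}

Build a balanced binary tree on the distinct release times. Assign each critical $(s,t)$ to the lowest node that contains all release times in $[s,t]$. Fix a node, and consider only the constraints assigned to it. Let $c$ be the first release time of its right child, or its only release time if it is a leaf. Every constraint under consideration has $s\le c\le t$ and uses only items released in the node.

Call a use of $a$ by $(s,t)$ \emph{closed} if $\Delta(s,y,t)\le p_a/2$ for some $y\in(r_a,c]$, and \emph{open} otherwise. Let $\tau_a$ be the largest $t$ among the closed uses of $a$, or $-\infty$ if there is none. Let $\beta_a$ be the smallest $t$ among its open uses, or $+\infty$ if there is none. For $X=(s,t)$ define
\[
R_1(X)=\{a: r_a\ge s,\ \tau_a\ge t,\ p_a\ge\pi(X)\},\qquad
R_2(X)=\{a: \beta_a\le t\le e_a,\ p_a\ge\pi(X)\}.
\]

\begin{lemma}\label{lem:two}
The set of items used by $X$ is exactly $R_1(X)\cup R_2(X)$.
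\end{lemma}

\begin{proof}
Every used item lies in the union by definition. We show that both sets are contained in $G(X)$.

Let $a\in R_1(X)$. Take a closed use $X'=(s',\tau_a)$ of $a$, with $\Delta(s',y,\tau_a)\le p_a/2$ and $y\in(r_a,c]$. Since $t\le\tau_a\le e_a$, we only need $D_a\le t$. If $s\ge s'$, then $\Delta(s,y,\tau_a)\le\Delta(s',y,\tau_a)$ because $X'$ is critical. If $s<s'$, then Lemma~\ref{lem:cross} gives $\Delta(s,s',\tau_a)<p_a/2$. In both cases $\Delta(s,y,\tau_a)\le p_a$. If we had $D_a>t$, then $\Delta(s,y,t)\le\Delta(s,y,\tau_a)-p_a\le0$. This is impossible, since $X$ is critical and $s<y\le t$.

Now let $a\in R_2(X)$, and take an open use $(s',\beta_a)$ of $a$. Since $D_a\le\beta_a\le t\le e_a$, we only need $r_a\ge s$. Otherwise $s'\le r_a<s\le c\le\beta_a\le t$. The use is open, so $\Delta(s',s,t)\ge\Delta(s',s,\beta_a)>p_a/2$. This contradicts Lemma~\ref{lem:cross}.
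\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For every machine and every critical $X$, one of $R_1(X)$ and $R_2(X)$ has mass at least $1/8$. Give that range the requirement $1$. For a fixed machine and node, the ranges $R_1$ are of kind (B) and the ranges $R_2$ are of kind (A). Each item belongs to $O(\log n)$ nodes, so the whole family is $O(m\log n)$-sparse. Apply Theorem~\ref{thm:multi} to $8x$ on the items outside $S$, and extend the deadlines by the selected items. By Lemma~\ref{lem:two} the new deadlines satisfy \eqref{eq:edf}. Their cost is $O(\log(m\log n))\OPT$.
\end{proof}

\section{Combining Nearly Feasible Solutions}\label{sec:drafts}

From now on let
\[
L=\lceil\log_2(2mH)\rceil,\qquad T=mL^6,\qquad \gamma=1/(mL^2).
\]
We work with a binary tree of depth $h=O(L)$ whose ordered leaves include all times. We identify a node with its interval of leaves. Let $A_v$ be the set of items whose interval contains $v$. Let $Q_v$ be the set of items whose interval meets $v$ without containing it. Each item lies in $Q_v$ for $O(L)$ nodes $v$. In both applications $A_v$ is empty at the root.

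\begin{definition}
A \emph{draft} consists of a selection $Y$ and, for every node $v$ and machine $i$, an integer function $\hat\ell_{v,i}(s)$ and a set $Z_{v,i}\subseteq Q_v$. We call these the \emph{claim} and the \emph{repair}. The claims at the root are zero, and
\begin{equation}\label{eq:repair}
\hat\ell_{v,i}(s)+\ell_i(A_t\setminus A_v,s;Z_{v,i})\le t-s\qquad\text{for all times $t\in v$ and $s\le t$.}
\end{equation}
The cost of the draft is $\cost(Y)+\gamma\sum_{v,i}\cost(Z_{v,i})$.
\end{definition}

The claim stands for the load $\ell_i(A_v,s;Y)$, but it may understate it. The repair completes the solution below $v$ on machine $i$ if the claim is true.

Given a claim, finding a cheapest repair is a covering integer program with at most $H^2$ constraints. The greedy algorithm approximates it within $1+\ln(H^2\pmax)=O(L)$ \cite{Wol82}. We always use this greedy repair, and we assign infinite cost to a claim that has no repair. Suppose that $Y^*\cap Q_v$ is a repair for every claim. Then
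\begin{equation}\label{eq:cheap}
\gamma\sum_{v,i}\cost(Z_{v,i})\le\gamma\cdot m\cdot O(L)\cdot O(L)\cost(Y^*)=O(\cost(Y^*)).
\end{equation}

Given drafts numbered $1,\dots,T$, choose three pairs of distinct drafts independently and uniformly. Let $\bar Y$ be the union of their selections. Call $(v,i)$ \emph{safe} if, for every $s$, some chosen draft $b$ has $\ell_i(A_v,s;\bar Y)\le\hat\ell^{\,b}_{v,i}(s)$.

\begin{lemma}\label{lem:combine}
Suppose that each $(v,i)$ is unsafe with probability $O(L^4/T^2)$. Then we can compute a feasible selection whose expected cost is $O(1)$ times the average cost of the drafts.
\end{lemma}

\begin{proof}
Start with $\bar Y$. For every unsafe $(v,i)$, add the repairs $Z^b_{u,i}$ of all $T$ drafts at the parent $u$ of $v$. The root is always safe.

Consider a constraint $(i,s,t)$. If the leaf $t$ is safe for $i$, then \eqref{eq:repair} at this leaf shows that $\bar Y$ satisfies the constraint. Otherwise some ancestor $u$ of $t$ is safe and has an unsafe child. For some $b$, the load from $A_u$ is at most $\hat\ell^{\,b}_{u,i}(s)$. We added $Z^b_{u,i}$, so \eqref{eq:repair} at $u$ gives the constraint.

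Let $C$ be the average cost of a draft. The expected cost of $\bar Y$ is at most $6C$. All repairs together cost at most $TC/\gamma$, and each is added with probability $O(L^4/T^2)$. They contribute $O(mL^6/T)\,C=O(C)$ in expectation.
\end{proof}

To verify the hypothesis we describe each draft $b$ by a non-negative vector $z^b$ and an error $E^b$. Call a pair $b,b'$ \emph{close} if
\[
E^b,E^{b'}\ge1\qquad\text{and}\qquad\|z^b-z^{b'}\|_1<E^b+E^{b'} .
\]
If the errors are integers, then
\begin{equation}\label{eq:close}
\sum_k\min\{z^b_k,z^{b'}_k\}>\max\bigl\{\|z^b\|_1-E^b,\ \|z^{b'}\|_1-E^{b'}\bigr\}
\quad\Longrightarrow\quad\text{$b,b'$ are close.}
\end{equation}
Indeed, the left side says that $\sum_k(z^b_k-z^{b'}_k)^+<E^b$ and $\sum_k(z^{b'}_k-z^b_k)^+<E^{b'}$.

\begin{lemma}\label{lem:pairs}
Suppose that $0\le E^b\le2^{O(L)}$ for all $b$, and that
\begin{equation}\label{eq:accurate}
E^b\le\tfrac1{16}\bigl(\|z^b-z^{b'}\|_1+E^b+E^{b'}\bigr)\qquad\text{for all $b'<b$.}
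\end{equation}
Then a uniformly random pair is close with probability $O(L/T)$.
\end{lemma}

\begin{proof}
If $b'<b$ are close, then \eqref{eq:accurate} gives $E^b\le(E^b+E^{b'})/8$, so $E^b\le E^{b'}$. Suppose that $b_1<b_2<b$ and that both $b_1$ and $b_2$ are close to $b$. Then
\[
\|z^{b_1}-z^{b_2}\|_1<E^{b_1}+E^{b_2}+2E^b\le E^{b_1}+3E^{b_2}.
\]
Now \eqref{eq:accurate} for $b_1<b_2$ gives $16E^{b_2}\le2E^{b_1}+4E^{b_2}$, that is, $E^{b_2}\le E^{b_1}/6$. So the errors of the earlier drafts close to $b$ decrease geometrically. They are all at least $1$, so there are $O(L)$ of them. Hence $O(TL)$ of the $\binom T2$ pairs are close.
\end{proof}

\section{Weighted Flow-time}\label{sec:flow}

In this section $g_j(t)=w_j(t-r_j)^q$, with $q\ge1$ and positive integer weights. If $m>\sqrt L$, then Theorem~\ref{thm:poly} already has ratio $O(\log m)$. So in the first two subsections we assume $m\le\sqrt L$.

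\subsection{Reduction to a tree}

We use the dyadic tree on $[0,H)$. For an internal node $v$, let $\mu_v=\max\{0,\min v-|v|\}$. For a leaf $t$, let $\mu_t=t+1$. These numbers start from $0$ at the root and never decrease along a downward path. The \emph{window} of a node $v$ with parent $u$ is $W_v=[\mu_u,\mu_v)$.

Each job released in $W_v$ receives an item with interval $v$. Let $N_v$ be the set of these items. The windows on the path to $t$ partition $[0,t]$, so the items of $j$ partition the times from $r_j$ onwards. The set $A_v$ contains one item for each job released before $\mu_v$.

An item $v$ of job $j$ lies within $[r_j,r_j+4|v|)$, so $j$ has at most four items of each length. If the item meets $[r_j,C_j)$, then $|v|\le C_j-r_j$. For a leaf this is clear, and for an internal node it follows from $r_j<\min v-|v|$. Summing over lengths gives $\cost(Y^*)\le8\cdot4^q\,\OPT$.

For a selection $Y$ and a machine $i$, whose index we omit, define
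\[
U_v=\ell(N_v,0;Y),\qquad
K_v=\max_{s\in W_v}\bigl(s+\ell(N_v,s;Y)\bigr),\qquad
B_v=\max_{0\le s<\mu_v}\bigl(s+\ell(A_v,s;Y)\bigr).
\]
An empty maximum is $0$. Thus $B_v$ is essentially the time at which the machine finishes the unselected work of $A_v$. These numbers lie in $[0,2H]$, and for a child $v$ of $u$ they satisfy
\begin{equation}\label{eq:rec}
B_v=\max\{B_u+U_v,\ K_v\}.
\end{equation}

\subsection{The dynamic program}

We compute the drafts in order. Draft $b$ has an integer $\tilde B^b_v\in[0,2H]$ for every node and machine, equal to $0$ at the root. Its claim is $\hat\ell_v(s)=\tilde B^b_v-s$ for $s<\mu_v$, and $0$ otherwise. Put $\tilde B^0_v=0$ and $M=32h$.

The number $\tilde B^b_v$ must lie on a grid $\Gamma^b_v$ that is fine near the earlier drafts. The grid consists of the integers in $[0,2H]$ of the form
\[
\tilde B^{b'}_v\pm y2^k,\qquad 0\le b'<b,\quad 0\le y\le M,\quad k\ge0 .
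\]
It contains $0$ and has $O(TL^2)$ points. Let $\gap^b_v$ be the number of consecutive integers in $[0,2H]$, immediately after $\tilde B^b_v$, that are not grid points. Consecutive numbers $o<o'$ of the form $y2^k$ satisfy $o'-o-1\le2o/M$. Therefore
\begin{equation}\label{eq:gap}
\gap^b_v\le\frac2M\,\bigl|\tilde B^b_v-\tilde B^{b'}_v\bigr|\qquad\text{for all $b'<b$.}
\end{equation}
We require the selection $Y^b$ to satisfy the following relaxation of \eqref{eq:rec}, on every machine and for every child $v$ of a node $u$:
\begin{equation}\label{eq:step}
\max\{\tilde B^b_u+U^b_v,\ K^b_v\}\le\tilde B^b_v+\gap^b_v .
\end{equation}

\begin{lemma}\label{lem:flowdraft}
In time polynomial in the input size and $\pmax$, we can compute such a draft of cost $O(\log m)\cost(Y^*)$.
\end{lemma}

\begin{proof}
A state is a node together with one grid point per machine. Given the states at $u$ and at its child $v$, condition \eqref{eq:step} is a covering program on $N_v$. We solve it by Corollary~\ref{cor:oracle}. The transition is charged the cost of this solution plus $\gamma$ times the cost of the repairs at $v$. The two children of $u$ are independent once the state at $u$ is fixed. So a bottom-up dynamic program finds the states of least total charge. The number of transitions is $H(mL)^{O(m)}$, which is polynomial in $H$ because $m\le\sqrt L$.

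To bound the charge, follow $Y^*$ from the root. Let $\tilde B_v$ be the largest grid point that is at most $\max\{\tilde B_u+U^*_v,K^*_v\}$. Then $Y^*$ satisfies \eqref{eq:step}, and $\tilde B_v\le B^*_v$ by \eqref{eq:rec} and induction.

We check that $Y^*\cap Q_v$ is a repair. For $s\ge\mu_v$, condition \eqref{eq:repair} is just \eqref{eq:cover}. For $s<\mu_v$, the load $U=\ell(A_t\setminus A_v,s;Y^*)$ does not depend on $s$. Applying \eqref{eq:cover} at the $s$ that attains $B^*_v$ gives $B^*_v+U\le t$. Hence $\tilde B_v-s+U\le t-s$. The lemma now follows from \eqref{eq:cheap} and Corollary~\ref{cor:oracle}.
\end{proof}

\begin{lemma}\label{lem:flowsafe}
Each $(v,i)$ is unsafe with probability $O(L^4/T^3)$.
\end{lemma}

\begin{proof}
Number the nodes on the path from the root to $v$ as $0,1,\dots,k$. For $s\ge\mu_v$, both the load and the claims are zero. Fix $l\in\{1,\dots,k\}$ and consider the times $s\in W_l$. For each draft $b$ define
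\[
z^b_l=\tilde B^b_l+\gap^b_l,\qquad
z^b_y=\tilde B^b_y+\gap^b_y-\tilde B^b_{y-1}\quad(l<y\le k),\qquad
E^b=\sum_{y=l}^k\gap^b_y .
\]
By \eqref{eq:step}, $z^b_l\ge K^b_l$ and $z^b_y\ge U^b_y$ for $y>l$. In particular $z^b$ is non-negative. Its partial sums telescope:
\[
z^b_l+\dots+z^b_y=\tilde B^b_y+\gap^b_l+\dots+\gap^b_y .
\]
Thus $\|z^b\|_1-E^b=\tilde B^b_v$, and $|\tilde B^b_y-\tilde B^{b'}_y|\le\|z^b-z^{b'}\|_1+E^b+E^{b'}$ for every $y$. Summing \eqref{eq:gap} over at most $h$ nodes gives \eqref{eq:accurate}.

Selecting more items can only decrease $K$ and $U$. So for each chosen pair $b,b'$ and each $s\in W_l$,
\[
s+\ell(A_v,s;\bar Y)\le\sum_{y=l}^k\min\{z^b_y,z^{b'}_y\}.
\]
If safety fails at $s$, the left side exceeds both $\tilde B^b_v$ and $\tilde B^{b'}_v$. By \eqref{eq:close}, all three pairs are then close. By Lemma~\ref{lem:pairs} this has probability $O(L^3/T^3)$. A union bound over $l$ finishes the proof.
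\end{proof}

Lemmas~\ref{lem:combine}, \ref{lem:flowdraft} and \ref{lem:flowsafe} give an $O(4^q\log m)$ approximation for the sum of $q$th powers, in time polynomial in the input size and $\pmax$.

\subsection{Removing the dependence on the processing lengths}

\begin{lemma}\label{lem:scale}
Suppose weighted flow-time has an $\alpha$ approximation whose running time is polynomial in the input size and $\pmax$. Then it has a polynomial time $O(\alpha)$ approximation.
\end{lemma}

\begin{proof}
Assume $n\ge2$. Guess a power of two $V\in[\OPT,2\,\OPT]$, and let $\Lambda=n^6$. Define
\[
J_k=\{j:\Lambda^k\le V/w_j<\Lambda^{k+1}\}.
\]
Every operation of a job in $J_k$ is shorter than $\Lambda^{k+1}$; we discard guesses for which this fails. Call $k$ a \emph{level} if $J_k\ne\emptyset$. Put $u_k=\Lambda^{k-1}$ and $J_{\le k}=\bigcup_{k'\le k}J_{k'}$.

\emph{Solving one level.} Take the jobs of $J_{\le k}$ that have an operation of length at least $u_k$. They all lie in $J_{k-1}\cup J_k$. Round their lengths down and their release times up to multiples of $u_k$. In units of $u_k$ the lengths are at most $\Lambda^2$, so the given algorithm runs in polynomial time. Let $F^k_j$ be the resulting flow-times, and let $F^k_j=0$ for the other jobs of $J_{\le k}$.

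Delaying the optimal schedule by $u_k$ makes it valid for the rounded instance and at most doubles the flow-times of these jobs. Each job occurs in at most two rounded instances. Hence $\sum_{k,j}w_jF^k_j\le4\alpha\,\OPT$.

The deadlines $C^k_j=r_j+F^k_j+(n+1)u_k$ satisfy \eqref{eq:edf} for $J_{\le k}$ with the original lengths. Indeed, the rounded work of the jobs with $[r_j,C^k_j]\subseteq[s,t]$ is done within $[s,t-nu_k]$, and rounding removed at most $nu_k$ work from each machine.

\emph{Merging the levels.} For each level $k$, take a grid with spacing $\delta_k=\Lambda^k/n$ and a uniformly random shift. The \emph{rank} of $j\in J_{k_0}$ is the largest level $k\ge k_0$ such that $k=k_0$ or the open interval $(r_j,C^k_j)$ contains a point of grid $k$. A job of rank $k$ receives as its deadline $D_j$ the first point of grid $k$ that is at least $C^k_j$.

We prove \eqref{eq:edf} by induction on the largest rank $k$ among the jobs with $[r_j,D_j]\subseteq[s,t]$. All these jobs lie in $J_{\le k}$. Let $t'$ be the last point of grid $k$ in $[s,t]$. The jobs released before $t'$ have $C^k_j\le t'$. For rank $k$ this holds because $D_j\le t'$, and for smaller ranks it holds because $(r_j,C^k_j)$ contains no point of grid $k$. So their work on each machine is at most $t'-s$. The remaining jobs have rank below $k$, so their work is at most $t-t'$ by induction.

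\emph{The cost.} A job of rank $k$ has $D_j-r_j\le F^k_j+2\delta_k$. If $j\in J_k$, then $w_j\delta_k\le V/n$. Consider the event that some interval $[r_j+F^k_j,C^k_j]$ contains a point of grid $k$. Its probability is at most $n^3(n+1)/\Lambda\le1/2$, and we resample the shifts until it does not occur. Then $j$ can have a rank $k>k_0$ only if grid $k$ meets $(r_j,r_j+F^k_j)$. After the conditioning, this has probability at most $2F^k_j/\delta_k$. So the expected cost is at most $5\sum_{k,j}w_jF^k_j+2V=O(\alpha)\OPT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Taking $q$th roots in the $O(4^q\log m)$ bound gives the statement for $\ell_q$-norms. For $q=1$, apply Lemma~\ref{lem:scale}.
\end{proof}

\section{General Delay Costs in Quasi-polynomial Time}\label{sec:quasi}

We return to the items of Section~\ref{sec:lp}, whose intervals no longer form a tree.

\subsection{Splitting the items}

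For each item, insert one private dummy leaf just before its interval and one just after it. The interval now consists of all leaves strictly between these two. Dummy leaves carry no constraints. Build a balanced binary tree on all leaves; its depth is $h=O(L)$.

Let $u$ be the lowest common ancestor of the two dummies of an item. Cut the item into its parts in the two children of $u$, and give each part the full cost. This at most doubles $\cost(Y^*)$. A feasible selection of parts gives a feasible selection of the original items at no greater cost. From now on we call the parts items.

Each item has a \emph{home} node and one private dummy leaf in that node. Its interval extends from this leaf, leftwards or rightwards, to the boundary of the home. The \emph{type} of the item is the depth of its home together with this direction. For a type $\theta$ whose depth is at most that of $v$, let $G_{v,\theta}$ be the set of items of type $\theta$ whose dummy leaf lies in $v$. If $v$ has left child $v_1$ and right child $v_2$, then
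\begin{equation}\label{eq:unions}
G_{v,\theta}=G_{v_1,\theta}\cup G_{v_2,\theta},\qquad
A_{v_1}=A_v\cup\bigcup_{\theta\text{ leftward}}G_{v_2,\theta},\qquad
A_{v_2}=A_v\cup\bigcup_{\theta\text{ rightward}}G_{v_1,\theta}.
\end{equation}
Here $\theta$ ranges over the types of depth at most that of $v$, and all unions are disjoint. So each of these sets is built from single items by at most $2h$ nested applications of \eqref{eq:unions}.

\subsection{The dynamic program}

Put $Y^0=\emptyset$, and suppose that $Y^1,\dots,Y^{b-1}$ have been computed. Consider a candidate selection $Y$, a set $G$ from \eqref{eq:unions}, a machine $i$, and an index $0\le b'<b$. Let $f^+(s)$ be the total size of the items of $G$ with $r_a\ge s$ that lie in $Y\setminus Y^{b'}$. Define $f^-(s)$ in the same way for $Y^{b'}\setminus Y$. Then
\[
\ell_i(G,s;Y)=\ell_i(G,s;Y^{b'})-f^+(s)+f^-(s).
\]

The \emph{summary} of $G$ holds estimates $\tilde f^+$ and $\tilde f^-$ for all $i$ and $b'$. We compute them along \eqref{eq:unions}, starting from the true values for single items. At each step we add the estimates of the parts. We then round the non-zero values to powers of $1+\eta$, upwards for $\tilde f^+$ and downwards for $\tilde f^-$. With $\eta=1/(200(2h+1))$ this gives
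\[
f^+\le\tilde f^+\le\tfrac{65}{64}f^+,\qquad \tfrac{63}{64}f^-\le\tilde f^-\le f^- .
\]
Each estimate is a non-increasing step function with $O(L^2)$ possible values and with steps at release times. So there are $2^{O(mTL^3)}$ possible summaries.

The summary of $A_v$ determines the claim
\[
\hat\ell_{v,i}(s)=\Bigl\lceil\max_{0\le b'<b}\bigl(\ell_i(A_v,s;Y^{b'})-\tilde f^+(s)+\tilde f^-(s)\bigr)\Bigr\rceil .
\]
Let $\rho^b(s)$ be the minimum of $f^+(s)+f^-(s)$ over $b'$, for the set $A_v$ and machine $i$. The bounds on the estimates give
\begin{equation}\label{eq:error}
0\le\ell_i(A_v,s;Y)-\hat\ell_{v,i}(s)\le\rho^b(s)/64 .
\end{equation}
Thus every selection $Y$ determines its claims and its greedy repairs. We let $Y^b$ be a selection that minimizes the cost of the resulting draft.

\begin{lemma}\label{lem:gendraft}
Draft $b$ has cost $O(\cost(Y^*))$ and can be computed in time $2^{m^2L^{O(1)}}$.
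\end{lemma}

\begin{proof}
For $Y=Y^*$, the claims are at most the true loads by \eqref{eq:error}. So $Y^*\cap Q_v$ is always a repair, and \eqref{eq:cheap} bounds the cost.

A state at $v$ consists of the summaries of $A_v$ and of all $G_{v,\theta}$. Consider the choices of items with dummy leaf in $v$ that produce the given summaries of the $G_{v,\theta}$. The value of the state is the least cost of such a choice, plus $\gamma$ times the cost of the repairs in the subtree of $v$.

At a leaf there is at most one item to decide. At an internal node, enumerate the summaries of all $G_{v_1,\theta}$ and $G_{v_2,\theta}$ that produce those of the $G_{v,\theta}$. By \eqref{eq:unions} they determine the summaries of $A_{v_1}$ and $A_{v_2}$, and hence the states of both children. There are $O(L)$ types, so the number of states and transitions is $2^{O(mTL^4)}$.
\end{proof}

\begin{lemma}\label{lem:gensafe}
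Each $(v,i)$ is unsafe with probability $O(L^4/T^2)$.
\end{lemma}

\begin{proof}
Let $z^b(s)$ be the vector indexed by the items $a\in A_v$ with $r_a\ge s$, whose entry is $p_{ia}$ if $a\notin Y^b$ and $0$ otherwise. Then $\|z^b(s)\|_1=\ell_i(A_v,s;Y^b)$. Also $\rho^b(s)\le\|z^b(s)-z^{b'}(s)\|_1$ for all $b'<b$.

Each $\rho^b$ is non-increasing, integer valued, and at most $H$. So we can divide the times $s$ into $O(TL)$ intervals, on each of which every $\rho^b$ is zero or varies by a factor of at most $2$. Fix one such interval, and let $s^*$ be its last time. The vectors $z^b(s^*)$ and the errors $E^b=\rho^b(s^*)/32$ satisfy \eqref{eq:accurate}.

Suppose that safety fails at some $s$ in this interval, and let $b,b'$ be a chosen pair. The load of $Y^b\cup Y^{b'}$ is the sum of the coordinatewise minimum of $z^b(s)$ and $z^{b'}(s)$. It is at least the load of $\bar Y$, so it exceeds both claims. By \eqref{eq:close}, the pair is close with respect to the vectors at $s$ and the integer errors in \eqref{eq:error}.

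Those errors are at most $E^b$ and $E^{b'}$, and passing from $s$ to $s^*$ can only decrease the distance between the vectors. So all three pairs are close with respect to the vectors $z^b(s^*)$ and errors $E^b$. By Lemma~\ref{lem:pairs} this has probability $O(L^3/T^3)$. A union bound over the $O(TL)$ intervals finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Lemmas~\ref{lem:combine}, \ref{lem:gendraft} and \ref{lem:gensafe} give an $O(1)$ approximation in time $2^{m^2L^{O(1)}}$. For $m\le L$ this is quasi-polynomial in $N$. For $m>L$, Theorem~\ref{thm:poly} has ratio $O(\log m)$.
\end{proof}

\section{Conclusion and Open Problems}

The approximability of weighted flow-time in the concurrent open shop is $\Theta(\log m)$. The same holds for general delay costs if time quasi-polynomial in $n$, $m$ and $\pmax$ is allowed.

The main remaining question is whether general costs admit the ratio $O(\log m)$ in polynomial time. By Theorem~\ref{thm:poly}, only the range $m=(\log n)^{o(1)}$ is open. Our approach falls short there because the summaries of Section~\ref{sec:quasi} need polylogarithmically many bits. A second question is whether the dependence on $\pmax$ can be removed for $\ell_q$-norms with $q>1$; the proof of Lemma~\ref{lem:scale} uses the linearity of the cost.

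\end{document}
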